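# Collapse and revival of spin helices in the Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cold-atom experiments suggest that spin helices relax diffusively in the isotropic spin-½ Heisenberg chain, a case that the hydrodynamic theory of helices does not cover. We determine the onset of this relaxation exactly, at long wavelength $\lambda$ and in the thermodynamic limit. The helix survives until $t\simeq(\lambda/2\pi)^2(2\ln\lambda+\ln\ln\lambda)$, so diffusive scaling fails. Its contrast then collapses and fully revives, following an explicit function with no adjustable parameter. Locally, the state is a Landau–Lifshitz breather whose random amplitude is set by zero-point fluctuations. We prove these statements from the Schrödinger equation, without assuming local equilibrium.

**Introduction —** Spin helices are product states whose orientation winds with a wavelength $\lambda$. They are easy to prepare in optical lattices, and their decay probes transport far from equilibrium [1,2]. Cecile, Gopalakrishnan, Vasseur and De Nardis [3] explained much of the observed behavior in the XXZ chain by combining generalized hydrodynamics with a local density approximation. At the isotropic point $\Delta=1$, however, that approximation predicts no relaxation. They argued that strings of size $\lambda$ give a decay time $\sim\lambda^2$, and left a quantitative theory open.

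The closest other work is that of Rodriguez-Nieva *et al.* [4]. Using spin-wave theory and simulations, they showed that quantum fluctuations trigger an instability of the helix. Symmetries, short-time expansions and spin-wave approximations were studied in [5], and exact decay curves are known at the free point $\Delta=0$ [6]. For classical waves, such instabilities are known to produce Akhmediev breathers and recurrences [7,8], also in the classical ferromagnet and for vortex filaments [9]. To our knowledge, no exact decay curve has been obtained for an infinite interacting quantum chain.

In this letter we obtain that curve at $\Delta=1$, through the first collapse and revival. The main text states the result and explains the mechanism. The proof is in the Supplementary Material.

**Helices and main result —** We evolve the state

$$|\psi_0\rangle=\bigotimes_{j=1}^L\Big(\cos\frac{\theta_j}2|\!\uparrow\rangle+\sin\frac{\theta_j}2|\!\downarrow\rangle\Big),\qquad\theta_j=\frac{2\pi j}\lambda,$$

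with $H=\sum_j\mathbf S_j\cdot\mathbf S_{j+1}$, on a ring holding $W=L/\lambda$ turns. The contrast is $C(t)=\frac4L\sum_j\cos\theta_j\langle S^z_j\rangle$. We set

$$\varepsilon=2\pi/\lambda,\qquad\Lambda=\ln(1/\varepsilon),\qquad x_j=\varepsilon j,\qquad\tau=\varepsilon^2t .$$

Since $H$ and $\psi_0$ are real, $C$ is even in $t$. We may therefore use the ferromagnetic sign, $H=\sum_jh_j$ with $h_j=(1-\sigma_j\cdot\sigma_{j+1})/4$. We choose spin axes so that the helix points along $m_0(x)=O(x)e_1$, where $O(x)$ is the rotation by $x$ about $e_3$. A tilde denotes components in the rotating frame, as in $\tilde\sigma_j=O(-x_j)\sigma_j$. Screw and reflection symmetry give $\langle\sigma_j\rangle=C\,m_0(x_j)$ [5].

**Theorem.** *Let $\lambda\to\infty$, either on the infinite chain or on rings with $W/\sqrt{\ln\lambda}\to\infty$. Define*

$$\tau_*=\ln\frac{64\pi\Lambda}{\varepsilon^2},\qquad s=\varepsilon^2t-\tau_* .\tag{1}$$

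*Then $C(t)-F(s)\to0$, uniformly over $t\ge0$ with $s$ bounded above, where*

$$F(s)=3-2\int_0^\infty dy\;e^{-y}\,\frac{1+ye^{s/2}}{\sqrt{1+y^2e^{s}}}.\tag{2}$$

*Moreover, for fixed $s$ and distinct sites with $\varepsilon j_i\to X_i$,*

$$\langle\sigma^{a_1}_{j_1}\cdots\sigma^{a_n}_{j_n}\rangle\to\mathbb E\prod_{i=1}^nB_\alpha^{a_i}(X_i,s).\tag{3}$$

*Here $B_\alpha$ is the breather (7), and $\alpha$ is a standard complex Gaussian, $\mathbb E|\alpha|^2=1$.*

The infinite chain means that $L\to\infty$ is taken first.

**Hydrodynamics —** Slow textures are described by the Landau–Lifshitz equation (see [10] for an earlier derivation from quantum dynamics),

$$\partial_\tau m=\tfrac12\,\partial_x(m\times m_x).\tag{4}$$

The helix is a stationary solution. Write $u=m-m_0$ and $u^\perp=(\tilde u_2,\tilde u_3)$. To linear order, the Fourier modes obey

$$\partial_\tau\hat u^\perp=\mathsf L(k)\hat u^\perp,\qquad\mathsf L(k)=-\frac12\begin{pmatrix}0&1-k^2\\k^2&0\end{pmatrix}.\tag{5}$$

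The growth rate $\Gamma(k)=\frac12|k|\sqrt{1-k^2}$ peaks at $k_0=1/\sqrt2$, where $\Gamma\simeq\frac14-(k-k_0)^2$.

**Linear regime —** The zero-point fluctuations of $\psi_0$ act as white noise of strength $\varepsilon$ in $u^\perp$. According to (5), the depletion $g=1-C$ then grows as

$$g\simeq\frac\varepsilon2\int_{-1}^1\frac{dk}{2\pi}\,e^{2\Gamma(k)\tau}\simeq\frac{\varepsilon\,e^{\tau/2}}{\sqrt{8\pi\tau}}\simeq2e^{s/2}.\tag{6}$$

This explains (1). The double logarithm arises because the amplified band narrows as $\tau^{-1/2}$. By the time the fluctuation is large, it is locally a single wave at $k_0$ with a Gaussian amplitude $\alpha$.

The main difficulty is that an infinite chain always contains rare regions that become nonlinear early. They release energy, which fast magnons could carry away to trigger other regions. We show that this process cannot outrun (6). The tool is the correspondence between spin textures and vortex filaments, in the weak form of Jerrard and Smets [11].

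**Nonlinear regime —** The wave at $k_0$ continues into the Akhmediev-type solution [7,9]

$$\tilde B_\alpha=(1-2n_1^2,\,-2n_1n_2,\,2n_1n_3),\qquad n=\frac{(\sin\xi,\ \sqrt2\cos\xi+\cosh v,\ -\sinh v)}{\cos\xi+\sqrt2\cosh v},\tag{7}$$

with $\xi=k_0x+\arg\alpha$ and $v=s/4+\ln|\alpha|$. It leaves the helix at $s=-\infty$ and returns to the same helix, with no phase shift, at $s=+\infty$.

The average of $\sin^2\xi/(a+\cos\xi)^2$ over $\xi$ is $a/\sqrt{a^2-1}-1$. A single breather therefore has contrast

$$3-\frac{2(1+q)}{\sqrt{1+q^2}},\qquad q=|\alpha|^2e^{s/2}.$$

Averaging over the exponential variable $|\alpha|^2$ gives (2). The collapse has a Gumbel-distributed delay, as in superfluorescence [12].

In terms of $p=e^{-s/2}$ and the Struve functions $\mathbf K_\nu=\mathbf H_\nu-Y_\nu$,

$$F=3+2p-\pi p\,[\mathbf K_0(p)+\mathbf K_1(p)].$$

Tabulated values give $F(0)\approx0.41$. The tails are $1-F\simeq2e^{s/2}$ as $s\to-\infty$ and $1-F\simeq s\,e^{-s/2}$ as $s\to+\infty$.

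**Discussion —** The scale $\lambda^2$ identified in [3] is the duration of the collapse, but the waiting time is logarithmically longer. In particular, $C\to1$ at every fixed $t/\lambda^2$, so there is no nontrivial diffusive scaling function. The first decay is also reversed: the infinite chain loses more than half of its contrast and then recovers all of it.

The theorem gives no rate of convergence, so we claim no quantitative agreement at the short wavelengths of present experiments. It also says nothing about times at which $s$ grows rapidly with $\lambda$, where we expect further unstable modes to cause the final relaxation.

---

# Supplementary Material

We work on rings with $W\ge\sqrt\Lambda$, for $0\le\tau\le3\Lambda$, and extend all fields periodically. This suffices: by the Lieb–Robinson bound [13], local expectations on the infinite chain are approximated, uniformly on bounded time intervals, by those on large rings with a nearby rational $\lambda$.

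The evolved state is $\psi$. The constants $c$, and those implied by $\lesssim$, may change from line to line but never depend on $\varepsilon$, $W$, position or time. Auxiliary symbols are local to each section.

## I. Energy bounds

Let $h_{jl}=(1-\sigma_j\cdot\sigma_l)/4$ be the singlet projector, so that $1-2h_{jl}$ exchanges two spins. Define $\tilde h_{jl}$ in the same way from $\tilde\sigma$. Two algebraic facts hold in either frame.

First, for any vector,

$$\|h_{jl}\psi\|\le\sum_{j\le i<l}\|h_i\psi\|.\tag{S1}$$

Indeed, for three spins the projectors vanish on total spin $3/2$. On the multiplicity space of total spin $1/2$ they project onto unit vectors with $a_{13}=a_{12}+a_{23}$, so the triangle inequality applies.

Second, for a unit vector $v$, the operator $Z=(\sigma_1-v)\times(\sigma_2-v)$ is odd under exchange and annihilates the coherent state $|v,v\rangle$. Hence

$$Z=hZN_v+N_vZh,\qquad N_v=1-|v,v\rangle\langle v,v|.\tag{S2}$$

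Energy conservation and screw symmetry give $4\langle h_j\rangle=1-\cos\varepsilon$. We write $b_j=(\tilde\sigma_j^2+i\tilde\sigma_j^3)/2$ and $n_j=b_j^\dagger b_j$, so that $g=2\langle n_j\rangle$.

**Lemma 1.** *We have $\langle\tilde h_j\rangle\lesssim\varepsilon^2(g+\varepsilon)$ and $g(\tau)\lesssim\varepsilon e^{1.1\tau}$.*

*Proof.* For $a,b\in\{2,3\}$, put

$$G=\frac{8\langle\tilde h_0\rangle}{\varepsilon^2},\quad\nu=\langle n_0n_1\rangle,\quad Y_a=\frac{\langle(\tilde\sigma_0\times\tilde\sigma_1)^a\rangle}\varepsilon,\quad M_{ab}=\tfrac12\langle\tilde\sigma^a_0\tilde\sigma^b_1+\tilde\sigma^b_0\tilde\sigma^a_1\rangle .$$

Then $\operatorname{tr}M\le2g-4\nu$. Also $-Y_3+iY_2=4\langle n_0b_1-b_0n_1\rangle/\varepsilon$. This operator maps the doubly flipped state to $\sqrt2$ times the singlet and annihilates the orthogonal states, so

$$Y_2^2+Y_3^2\le4G\nu .$$

In the rotating frame, energy conservation and the Heisenberg equation read

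$$G\cos\varepsilon=\frac{2(1-\cos\varepsilon)}{\varepsilon^2}M_{33}-\frac{2\sin\varepsilon}\varepsilon Y_3,\qquad\dot g=\frac{\sin\varepsilon}{2\varepsilon}Y_2-\frac{1-\cos\varepsilon}{\varepsilon^2}M_{23}.$$

Thus $G\lesssim1$. Up to $O(\varepsilon^2)$, we have $G=M_{33}-2Y_3$ and $2\dot g=Y_2-M_{23}$.

Next we show that $M$ is nearly positive. Let $w_j$ be a fixed unit transverse component of $\tilde\sigma_j$. Expanding $\langle(w_1+\dots+w_\ell)^2\rangle\ge0$ and using translation invariance gives

$$0\le\ell^{-1}+(1-\ell^{-1})\langle w_0w_1\rangle+\langle X(w_1-w_0)\rangle,$$

where $X=\sum_{r=1}^{\ell}\omega_rw_{-r}$ with $0\le\omega_r\le1$. Since $[b_j,b_j^\dagger]\le1$, we have $\|X\psi\|\lesssim\ell\sqrt g+\sqrt\ell$. Since $w_1-w_0$ is odd under exchange, the last term is at most $4\|X\psi\|\|\tilde h_0\psi\|$. Taking $\ell\simeq\eta/\varepsilon$ with $\eta$ small yields

$$M\ge-\mu,\qquad\mu=c\,[\eta(g+G)+\varepsilon/\eta].$$

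Hence $M_{33}\le2g-4\nu+\mu$ and $|M_{23}|\le g-2\nu+\mu$. It follows that $G\le2g+4\sqrt{G\nu}+O(\mu)$. Since $\nu\le g/2$, this gives $G\lesssim g+\varepsilon/\eta$. Furthermore,

$$Y_2^2\le4\nu\,[2g-4\nu+O(\mu)]-8\nu Y_3-Y_3^2\le4\nu\,[2g+O(\mu)].$$

So $|Y_2|\le g+2\nu+O(\mu)$ and $\dot g\le g+O(\mu)$. Fixing $\eta$ small proves the lemma. ∎

## II. Linear growth of quantum fluctuations

A *test function* is a real $f=(f_2,f_3)$ with $\hat f\in C_c^\infty$. Let $\|f\|$ be its $W^{4,1}$ norm, and let $f^{(\tau)}$ have Fourier transform $e^{\tau\mathsf L^T}\hat f$.

Since $\mathsf L^2=\Gamma^2$, on compact sets of $k$ we have

$$\|e^{\tau\mathsf L(k)}\|\lesssim e^{\tau/4-c\tau(|k|-k_0)^2}.$$

By Duhamel's formula, each $k$-derivative costs a factor $1+\tau$. Hence, for all $a$ and $n$,

$$|\partial_x^af^{(\tau)}(x)|\lesssim(1+\tau)^ne^{\tau/4}(1+|x|)^{-n}.\tag{S3}$$

Define $S(f)=\varepsilon\sum_{j\in\mathbb Z}f(x_j)\cdot\tilde\sigma_j^\perp$, and let $f_{\rm per}$ be the periodization of $f$ on the ring.

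**Lemma 2.** *If $\|f^{(\tau')}\|\lesssim\varepsilon^{-2/3}$ for $\tau'\le\tau$, then*

$$\Big|\langle e^{iS(f)}\rangle_\tau-\prod_{j=1}^L\cos\big(\varepsilon|f^{(\tau)}_{\rm per}(x_j)|\big)\Big|\lesssim\int_0^\tau\|f^{(\tau')}\|\,[g(\tau-\tau')+\varepsilon^{2/3}]\,d\tau'.$$

*Proof.* The product equals $\langle e^{iS(f^{(\tau)})}\rangle_0$. We interpolate using $S=S(f^{(\tau-\tau')})$ at time $\tau'$, and write $f$ for the current test function. The derivative of $\langle e^{iS}\rangle$ is an average of matrix elements of $\dot S$ between vectors $\psi'=e^{iaS}\psi$ with $|a|\le1$.

The unitary $e^{iaS}$ rotates each spin by $O(\varepsilon\|f\|)$, and neighboring rotations differ by $O(\varepsilon^2\|f\|)$. With $\mu=g+\varepsilon^{2/3}$, Lemma 1 gives

$$\|b_j\psi'\|^2\lesssim\mu,\qquad\|\tilde h_j\psi'\|^2\lesssim\varepsilon^2\mu .$$

Insert $\sigma_j=m_0(x_j)+u_j$ into $\dot\sigma_j=\sigma_j\times(\sigma_{j+1}+\sigma_{j-1})/2\varepsilon^2$. The terms linear in $u^\perp$ cancel the time derivative of $f$, up to a discretization error $O(\varepsilon^2\|f\|)$. The terms linear in $\tilde u_j^1=-2n_j$ contribute $O(\mu\|f\|)$. What remains is

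$$-\frac1{2\varepsilon}\sum_j[(Of)(x_{j+1})-(Of)(x_j)]\cdot(u_j\times u_{j+1}).$$

It suffices to bound the matrix elements of $u_j\times u_{j+1}$ by $O(\varepsilon\mu)$. For the part $\tilde u_j\times\tilde u_{j+1}$, this follows from (S2). The rest is $O(\varepsilon)$ times products of $b,b^\dagger,n$ on the two sites. Each product has a $b^\dagger$ on the left and a $b$ on the right, and so is $O(\mu)$, except for $b_jb_{j+1}$ and its adjoint.

In that term, replace $b_{j+1}$ by its average $\bar b$ over the $\ell\simeq\varepsilon^{-2/3}$ sites following $j$. By (S1), the required exchanges cost $O(\ell\varepsilon\sqrt\mu)=O(\mu)$. Finally, $\|\bar b^\dagger\psi'\|^2\lesssim\mu+1/\ell\lesssim\mu$, so $\bar b\,b_j$ has matrix elements $O(\mu)$. ∎

## III. A classical process for the magnetization

For fields $m,J$ with $\partial_\tau m=\partial_xJ$, we measure the failure of (4) by the defect

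$$\mathfrak d=\big|J-\tfrac12m\times m_x\big|+\big||m|^2-1\big|(1+|m_x|)+|m\cdot m_x|.$$

**Lemma 3.** *There are random fields $m,J$, smooth in $x$, with $\partial_\tau m=\partial_xJ$ and $|m|\le6$. Their law is invariant under lattice screw translations. With $u=m-m_0$:*

*(a) $\mathbb E\,m\cdot m_0=C$ and $\mathbb E\,\mathfrak d\lesssim g/\Lambda+\Lambda^c\varepsilon^{2/5}$.*

*(b) $\mathbb E(|u|^2+|u_x|^2)\lesssim g+\Lambda^c\varepsilon^{2/5}$.*

*(c) $\mathbb E\,e^{i\int f\cdot u^\perp}=\langle e^{iS(\kappa*f)}\rangle+O(\varepsilon\|f\|^2)$, where $\kappa$ is a mollifier of width $1/\Lambda$.*

*(d) For distinct sites, $\langle\prod_i\sigma^{a_i}_{j_i}\rangle=\mathbb E\prod_im^{a_i}(x_{j_i})+o(1)$. Also $\mathbb E|m(x)-m(x')|^2\le|x-x'|^2+o(1)$.*

*Proof.* **The field at one time.** Consider the generalized measurement $\Pi(p)=\bigotimes_j(1+p_j\cdot\sigma_j)$, where each $p_j$ ranges over the unit ball with the uniform probability measure. The outcome has density $Q(p)=\langle\Pi(p)\rangle>0$, and $5p_j$ is an unbiased estimator of $\sigma_j$. We use only this probability law; the quantum evolution is not disturbed.

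Let $\varphi(x)=\Lambda\varphi_1(\Lambda x)$, where $\varphi_1$ is an even Schwartz probability density with Fourier support in $[-1,1]$. Put $\kappa=\varphi*\varphi$ and $\Phi=\varphi O$. For a lattice field $z$, define

$$(\Phi z)(x)=\varepsilon\sum_j\Phi(x-x_j)z_j,\qquad[z](x)=\varepsilon\sum_j(\kappa O)(x-x_j)z_j .$$

Let $\xi_j$ be independent isotropic vectors in the unit ball, with a density that is the square of a $C_c^\infty$ function. Set

$$y_l=5(\Phi p)(x_l)+\xi_l,\qquad m=\Phi y=[5p]+\Phi\xi .$$

The last equality follows from Poisson summation, as does $|m|\le6$. The noise $\Phi\xi$ and its derivative have variance $O(\Lambda^c\varepsilon)$.

The first claim in (a) is immediate, and (c) follows by expanding the exponential site by site. For (d), the smoothing moves each spin by a distance $O(1/\Lambda)$ in $x$. By (S1), this changes a correlation function by $O(1/\Lambda)$. The inequality in (d) then follows from $8\langle h_{jl}\rangle\le(x_j-x_l)^2$.

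**The dynamics.** For a bounded function $F(y)$, write $\bar F(p)$ for its average over $\xi$. We have $\partial_\tau Q=\varepsilon^{-2}\sum_jQ_j$ with $Q_j=\langle i[h_j,\Pi]\rangle$. This function is odd under $p_j\leftrightarrow p_{j+1}$, and Cauchy–Schwarz gives $\int|Q_j|\lesssim\|h_j\psi\|\lesssim\varepsilon$.

Let $p^a$, $0\le a\le1$, interpolate linearly between $p$ and its exchanged version. Define $\beta_j(y)$ by

$$\mathbb E[F\beta_j]=\frac5{2\varepsilon}\int dp\;Q_j(p)\,(p_j-p_{j+1})\int_0^1\bar F(p^a)\,da .$$

This is possible because $Q>0$ on a convex domain, so the right side vanishes on null sets of $y$. Clearly $\mathbb E|\beta_j|\lesssim1$. Antisymmetrizing $\int Q_j\bar F$ shows that the law of $y$ solves the continuity equation for

$$\dot y_l=\sum_j[\Phi(x_l-x_j)-\Phi(x_l-x_{j+1})]\,\beta_j(y).$$

We now use the superposition principle [14]. It states that a weakly continuous family of probability measures on $\mathbb R^d$, solving a continuity equation with integrable drift, consists of the marginals of a random integral curve of that drift. Average the law of this curve over screw translations. Then $\partial_\tau m=\partial_xJ$, with

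$$J(x)=\sum_j\int_{x_j}^{x_{j+1}}(\kappa O)(x-x')\,\beta_j\,dx' .$$

**Conditional spins.** Let $\varrho_j$ be the state of spins $j,j+1$ conditioned on the outcomes at all other sites. Put

$$a_j=\operatorname{tr}\varrho_j\sigma_j,\qquad d_j=\frac{\operatorname{tr}\varrho_j(\sigma_{j+1}-\sigma_j)}\varepsilon,\qquad q_j=\frac{\operatorname{tr}\varrho_j(\sigma_j\times\sigma_{j+1})}\varepsilon .$$

Both $d_j$ and $q_j$ are $O(\sqrt{\operatorname{tr}\varrho_jh_j}/\varepsilon)$, so they have bounded mean square.

Write $X\approx X'$ if $|\mathbb E[F(y)(X-X')]|\lesssim\Lambda^c\sqrt\varepsilon$ for every $|F|\le1$. We claim

$$5p_j\approx a_j,\qquad5(p_{j+1}-p_j)/\varepsilon\approx d_j,\qquad2\beta_j\approx q_j.\tag{S4}$$

Each relation would be exact if $\bar F$ did not depend on $p_j,p_{j+1}$. By the Hellinger bound for product measures, shifting the law of $\xi$ changes it in total variation by at most a constant times the $\ell^2$ norm of the shift. So changing $p_j,p_{j+1}$ changes $\bar F$ by $O(\Lambda^c\varepsilon^{1/2})$, and exchanging them changes it by $O(\Lambda^c\varepsilon^{3/2})$. This proves the first and third relations.

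For the second, symmetrize $\bar F$ under the exchange. Only the odd part of $Q$ then contributes, and it has $L^1$ norm $O(\varepsilon)$. This proves (S4). Consequently,

$$m\approx[a],\qquad m_x\approx[d],\qquad2J\approx[q].$$

**Near purity.** Take probability weights $\omega_l$ on the sites other than $j,j+1$, and put $X=5\sum_l\omega_l\tilde p_l$. Expanding the square gives

$$\mathbb E\big[1-|a_j|^2+|\tilde a_j-X|^2\big]\le8\sum_l\omega_l\langle\tilde h_{jl}\rangle+25\sum_l\omega_l^2.\tag{S5}$$

By (S1) and Lemma 1, $\langle\tilde h_{jl}\rangle\lesssim(g+\varepsilon)(x_j-x_l)^2$. Uniform weights on $[\varepsilon^2(g+\varepsilon)]^{-1/3}$ neighboring sites give

$$\mathbb E(1-|a_j|^2)\lesssim[\varepsilon^2(g+\varepsilon)]^{1/3}.$$

Now take $\omega_l=\varepsilon\kappa(x-x_l)$. Removing the two sites costs $O(\varepsilon\Lambda)$. For $\alpha_j=O(x-x_j)a_j-m(x)$, we obtain

$$\mathbb E|\alpha_j|^2\lesssim(g+\varepsilon)[\Lambda^{-2}+(x-x_j)^2]+\varepsilon\Lambda .$$

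**The defect.** Apply (S2) with $v$ along $a_j$. Since $\operatorname{tr}\varrho_jN_v\lesssim1-|a_j|^2+\operatorname{tr}\varrho_jh_j$, the Cauchy–Schwarz and Young inequalities give

$$\mathbb E|q_j-a_j\times d_j|\lesssim[\varepsilon^2(g+\varepsilon)]^{1/6}\lesssim g/\Lambda+\Lambda^c\varepsilon^{2/5}.$$

Put $\delta_j=O(x-x_j)d_j-m_0'(x)$. Lemma 1 gives $\mathbb E|\delta_j|^2\lesssim g+\varepsilon$. Expanding in $\alpha_j$ and $\delta_j$, we find

$$2J-m\times m_x\approx[q-a\times d]+\varepsilon\sum_j\kappa(x-x_j)\,\alpha_j\times\delta_j,$$

$$1-|m|^2\approx\varepsilon\sum_j\kappa(x-x_j)\big(1-|a_j|^2+|\alpha_j|^2\big).$$

The left sides are functions of $y$, so duality bounds their mean absolute values. Up to $O(\Lambda^c\varepsilon^{2/5})$, the bounds are $O(g/\Lambda)$ and $O(g/\Lambda^2)$, respectively. The field $m$ contains only frequencies $O(\Lambda)$, so a derivative costs a factor $O(\Lambda)$. This proves (a).

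Finally, $\mathbb E|u|^2=2g+\mathbb E(|m|^2-1)$. Since $\sum_j\kappa'(x-x_j)=0$,

$$\mathbb E|\tilde m_x|^2=-4\varepsilon^2\sum_{j\ne l}\kappa'(x-x_j)\kappa'(x-x_l)\langle\tilde h_{jl}\rangle+O(\Lambda^c\varepsilon)\lesssim g+\Lambda^c\varepsilon .$$

This proves (b). ∎

## IV. Local stability of the helix

The next lemma is deterministic. Given $\eta>0$ and $T$, put $R=e^{\eta T}$ and $\varpi(x)=(1+|x|/RT)^{-2}$. Let $\partial_\tau m=\partial_xJ$ on $\mathbb R\times[0,T]$, with $|m|\le6$, $m_x\in L^2_{\rm loc}$ and $J\in L^1_{\rm loc}$. For a kernel $P$, define

$$A=\int\varpi\,|P*u(\cdot,0)|,\qquad M=\int\varpi\,|u(\cdot,0)|^2,$$

$$E(\tau)=\int\varpi\,(|u|^2+|u_x|^2),\qquad\mathfrak D(\tau)=\int\varpi\,\mathfrak d,\qquad\bar{\mathfrak D}=\mathfrak D(0)+\mathfrak D(T)+\int_0^T\mathfrak D .$$

**Lemma 4.** *There is a fixed $P$ with $\hat P\in C_c^\infty$ such that, for every $\eta>0$ and $T\ge T_0(\eta)$,*

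$$\int_0^1|u(x,T)|^2dx\le R^8\big(e^{T/2}A^2+e^{T/4}M+e^{T/4}\bar{\mathfrak D}\big)+R^{-4/3}\int_0^Te^{(T-\tau)/4}E\,d\tau .$$

The weight $\varpi$ has mass $2RT$. The energy density therefore enters with the small factor $TR^{-1/3}$, which is what controls the rare regions.

*Proof.* Let $Z$ be the right side with $R^8$ replaced by $R^7$ and $R^{-4/3}$ by $R^{-2}$. We bound the left side by $R^{2/3}Z$. Since $|u|\le7$, we may assume $Z\le49R^{-2/3}$. Two large absolute constants are chosen below, first $c_1$ and then $N$. We take $\hat P=1$ on $[-N-2,N+2]$.

**The filament.** Let $\gamma_x=m$ and $\gamma_\tau=J$. Use cylindrical coordinates $(r,\vartheta,z)$ for $\gamma$, with $e_\vartheta=m_0(\vartheta)$ and $e_r=-m_0'(\vartheta)$. The helix corresponds to the unit circle, with $\vartheta=x$. Put

$$\rho=r-1,\qquad\mathfrak k=\min(\rho^2,1)+|m-e_\vartheta|^2 .$$

For every smooth vector field $X$, the identity underlying [11] is

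$$\partial_\tau(X(\gamma)\cdot m)-\partial_x(X(\gamma)\cdot J)=\operatorname{curl}X\cdot(J\times m),\qquad J\times m=\tfrac12m_x+O(\mathfrak d).\tag{S6}$$

We fix the integration constant by $\gamma(x,0)=e_r(x)+U(x)$, where

$$U=U^h+\int_0^xP*u,\qquad\hat U^h=(1-\hat P)\,\hat u/ik .$$

Thus $U^h$ is the convolution of $u$ with a bounded, rapidly decaying kernel. Define

$$\ell(\tau)=R+c_1R(T-\tau),\qquad\chi=\min\big(1,e^{-(|x|-\ell)/R}\big),\qquad\mathcal K(\tau)=\int\chi\,\mathfrak k .$$

Initially $\mathfrak k\lesssim|u|^2+|U|^2$. Cauchy–Schwarz gives $\int\chi(|u|^2+|U|^2)\lesssim R^3M$.

We argue by continuity. Assume that, up to the time considered, a continuous lift of $\vartheta$ satisfies

$$|\rho|+|\vartheta-x|\le1/N\qquad\text{for }|x|\le\ell+4R.\tag{S7}$$

At time zero the left side is $O(\sqrt Z)$. For the rest of this proof, $\|\cdot\|$ is the $L^2$ norm on $|x|\le\ell+R$.

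**Step 1: an almost conserved quantity.** Let $f\in C_c^\infty(0,\infty)$, with $f(1)=1$ and $f'(1)=0$. The field $X=f(r)e_\vartheta$ has curl $\omega e_3$, where $\omega=f'+f/r$. For $k_f=1-fm_\vartheta$ and a Lipschitz weight $\zeta$, (S6) gives

$$\frac d{d\tau}\int\zeta k_f=\int\zeta_\tau k_f+\frac12\int\zeta\,\omega'm_rm_z+\frac12\int\zeta_x\big[(\omega-f)m_z+f\,(e_\vartheta\times m)\cdot(m_x+e_r)\big],$$

up to $O\big(\int(|\zeta|+|\zeta_x|)\,\mathfrak d\big)$. The bracket is $O\big(\mathfrak k+\sqrt{\mathfrak k}\,(|u|+|u_x|)\big)$.

We use two choices of $f$.

- Let $f_0=(r+1/r)/2$ for $|\rho|\le1/2$. There $\omega'=0$.
- Let $0\le f_1\le1$ with $1-f_1\gtrsim\min(\rho^2,1)$. Then $k_{f_1}\ge c\,\mathfrak k-O(\mathfrak d)$ everywhere.

Let $\theta$ equal $1$ for $|x|\le\ell$ and fall linearly to $0$ at $|x|=\ell+R$. Set

$$K=\int\chi\,[\theta k_{f_0}+(1-\theta)k_{f_1}].$$

The $\omega'$ term is supported in $|x|>\ell$, where $\chi_\tau=-c_1\chi$. For large $c_1$, it is absorbed by $\chi_\tau k_{f_1}$. Also $k_{f_0}-k_{f_1}=O(\rho^2)$. With $K_+=\max(K,0)$, we obtain for any fixed $\eta_1>0$

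$$\dot K\le c\|\rho\|^2+\eta_1\mathcal K+c_{\eta_1}(E/R^2+\mathfrak D),\qquad\mathcal K\lesssim K_++\|\rho\|^2+\mathfrak D.\tag{S8}$$

**Step 2: the long waves.** For functions $a,b$ of $\vartheta$, the field $X=a\rho\nabla\vartheta+b\nabla z$ has curl $(ae_3+b'e_r)/r$. Suppose that $a,b$ are supported inside the region (S7). Use (S6), integrate by parts, and insert $m_\vartheta/r=1-\rho+O(\mathfrak k+\mathfrak d)$. This gives

$$\frac d{d\tau}\int(a\rho\,d\vartheta+b\,dz)=\int\Big(a_\tau+\frac{b'''+b'}2\Big)\rho\,d\vartheta+\int\Big(b_\tau-\frac{a'}2\Big)dz,\tag{S9}$$

up to $O\big(\int(|a|+|a'|+|b'|+|b''|)(\mathfrak k+\mathfrak d)\,dx\big)$.

Let $p(x)=N\varphi_1(Nx)$. Fix a time $\tau$, and a smooth cutoff $\zeta(\vartheta)$ equal to $1$ for $|\vartheta|\le\ell(\tau)+2R$ and to $0$ beyond $\ell(\tau)+3R$. For $|x_0|\le\ell+R$, define

$$\bar\rho(x_0)=\int p(\vartheta-x_0)\,\zeta\rho\,d\vartheta .$$

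By (S7), $p(\vartheta(x)-x_0)\lesssim N(1+N|x-x_0|)^{-4}$. Together with $|\rho_x|\le\sqrt{\mathfrak k}$, this gives

$$\|\rho-\bar\rho\|\lesssim\sqrt{\mathcal K}/N.\tag{S10}$$

Solve $a_\tau=-(b'''+b')/2$ and $b_\tau=a'/2$ backward from $(a,b)=(p(\cdot-x_0),0)$. The generator again squares to $\Gamma^2$, so (S3) applies. Insert $(\zeta a,\zeta b)$ into (S9). Derivatives of $\zeta$ act at distance at least $R$ from $x_0$. Taking $n$ large in (S3) makes their contribution $O(e^{-2T}\sqrt{\mathcal K})$.

At time zero, the functional equals

$$\int\zeta\,(a\,e_r\cdot U+b\,u_3)\,dx+O(T^ce^{\tau/4}R^3M).$$

The parts containing $U^h$ and $u-P*u$ vanish by Fourier support once $\zeta$ is removed, which costs $O(e^{-2T}\sqrt M)$. The rest is $O(T^ce^{\tau/4}A)$.

Put $I(\tau)=\int_0^\tau e^{(T-\tau')/4}\mathcal K\,d\tau'$. Taking the $L^2$ norm in $x_0$ and using Minkowski's inequality, we get

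$$\|\bar\rho\|\le T^ce^{-(T-\tau)/4}(\sqrt Z+I)+e^{-T}\sqrt I.\tag{S11}$$

Now choose $N$ large and $\eta_1$ small. Equations (S8) and (S10) become

$$\dot K\le\tfrac18K_++c\,(\|\bar\rho\|^2+E/R^2+\mathfrak D),\qquad\mathcal K\lesssim K_++\|\bar\rho\|^2+\mathfrak D .$$

Gronwall's inequality and (S11) give

$$e^{(T-\tau)/4}\mathcal K(\tau)\lesssim T^c(Z+I^2)+e^{-T}I+e^{(T-\tau)/4}\mathfrak D(\tau).$$

Integrating in time yields $I\le T^c(Z+I^2)$. Since $I$ is continuous and starts at zero,

$$I\lesssim T^cZ,\qquad\mathcal K(\tau)\lesssim T^cZ+\mathfrak D(\tau).\tag{S12}$$

**Step 3: the phase.** In the region (S7), we have $|\vartheta_x-1|\lesssim\sqrt{\mathfrak k}$ and $|\vartheta_\tau|\lesssim\sqrt{\mathfrak k}\,(1+|u_x|)+\mathfrak d$. On an interval of length $\sqrt R$, the oscillation of $\vartheta-x$ is therefore $O(R^{1/4}\sqrt{\mathcal K})$. Its mean over that interval changes at a rate

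$$\lesssim\sqrt{\mathcal K}+\sqrt{\mathcal KE/R}+\mathfrak D\le\sqrt{\mathcal K}+\sqrt R\,(\mathcal K+E/R^2)+\mathfrak D .$$

Sobolev's inequality gives $\rho^2\lesssim\mathcal K$. Using (S12), we conclude that

$$\rho^2+(\vartheta-x)^2\lesssim\sqrt R\,[T^cZ+\mathfrak D(\tau)].\tag{S13}$$

The right side tends to zero as $T\to\infty$ whenever $\mathfrak D(\tau)\le1/R$. The other times have measure at most $R^{-4}$.

Since $\int E\,d\tau\le R^2$, the integral of $|J|$ over a unit interval and a time $2R^{-4}$ is $O(1/R)$. As $\gamma$ is Lipschitz in $x$, it moves by only $O(R^{-1/2})$ in that time. Thus (S7) improves strictly at every time, and it holds on all of $[0,T]$.

Finally, $|u|^2\lesssim\mathfrak k+(\vartheta-x)^2$. Equations (S12) and (S13) give $\int_0^1|u(x,T)|^2dx\le T^c\sqrt R\,Z\le R^{2/3}Z$. ∎

## V. Sharp bound on the depletion

Define

$$\delta(\tau)^2=\frac{\varepsilon e^{\tau/2}}{\sqrt{1+\tau}},\qquad\mathfrak g(\tau)=\delta(\tau)^2+\varepsilon^{0.53}e^{0.26\tau}.$$

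This envelope satisfies $\mathfrak g(\tau-\tau')\lesssim e^{-0.26\tau'}\mathfrak g(\tau)$.

**Proposition 5.** *We have $g\lesssim\mathfrak g$. In particular, $g(\tau)\lesssim e^{s/2}+o(1)$ for all $\tau\le\tau_*+s$, at fixed $s$.*

*Proof.* Let $\mathcal H=\sup_{\tau\le3\Lambda}g/\mathfrak g$, which is finite for each $\varepsilon$. Lemma 1 gives $g\lesssim\mathfrak g$ for $\tau\le0.55\Lambda$. At later times, the error $\Lambda^c\varepsilon^{2/5}$ of Lemma 3 is smaller than $\mathfrak g$.

We first bound the long waves. Fix a test function $f$ and let $X=\int f\cdot u^\perp$. Parseval's identity gives

$$\varepsilon^2\sum_{j=1}^L|f^{(\tau)}_{\rm per}(x_j)|^2=\frac\varepsilon{2\pi W}\sum_{k\in\mathbb Z/W}\big|e^{\tau\mathsf L(k)^T}\hat f(k)\big|^2\lesssim\delta(\tau)^2.\tag{S14}$$

Combine Lemmas 2 and 3(c) with $1-\sin z/z\gtrsim\min(1,z^2)$. For $\tau\ge1$ and every $\theta>0$, this yields

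$$\mathbb E\min(1,\theta^2X^2)\lesssim\theta^2\delta^2+\theta(\mathcal H+1)\mathfrak g.\tag{S15}$$

If $\theta\mathfrak g\ge1$, this is trivial. Otherwise, the hypothesis of Lemma 2 holds by (S3).

Each component of $P*u(x)$ is such an $X$, plus a term controlled by $|\tilde u_1|\le(|u|^2+\mathfrak d)/2$. Split $X$ at $|X|=1/\theta$, with $\theta^2=R^8e^{T/2}$. Equation (S15) bounds the mean square of the smaller part. It also gives

$$\mathbb P(|X|>y)\lesssim\delta^2/y^2+(\mathcal H+1)\mathfrak g/y .$$

Since $X$ is bounded, integrating this tail bounds the mean of the larger part, with a loss $\ln\theta\lesssim T$. Therefore, for $\tau\ge0.55\Lambda$ and $A$ evaluated at time $\tau-T$,

$$\mathbb E\min(49,\theta^2A^2)\lesssim\big(c_T+\mathcal HR^{11}e^{-0.01T}\big)\,\mathfrak g(\tau),$$

where $c_T$ depends only on $T$ and $\eta$.

Apply Lemma 4 on $[\tau-T,\tau]$. Its left side is at most $49$, so we may truncate the term in $A$. Taking expectations and using Lemma 3, we obtain

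$$\frac{g(\tau)}{\mathfrak g(\tau)}\le c_T+c\,\mathcal H\Big(R^{11}e^{-0.01T}+TR^{-1/3}+\frac{c_T}\Lambda\Big).$$

Choose $\eta=10^{-4}$, then $T$ large, and then $\varepsilon$ small. The coefficient of $\mathcal H$ falls below $1/2$, so $\mathcal H\lesssim1$. ∎

## VI. The breather

We verify that (7) solves (4), using the Bäcklund ("bicycle") transformation of the circle [16]. Regard $n$ in (7) as the rotating-frame components of a unit vector field. Differentiation gives, in the laboratory frame,

$$n_x=-\frac{m_0-(n\cdot m_0)n}{\sqrt2},\qquad n_s=-\frac{e_3-n_3n}{2\sqrt2}+\frac{m_0\times n}4 .$$

Let $\mathcal R=2nn^T-1$ and $\gamma=e_r(x)+2\sqrt2\,n+se_3/2$. Then $\gamma_x=\mathcal Rm_0$. The rotation $\mathcal R$ has angular velocity $2n\times n_x=\sqrt2\,m_0\times n$, which is orthogonal to $\gamma_x$. Hence

$$\gamma_x\times\gamma_{xx}=\mathcal Re_3+\sqrt2\,m_0\times n=2\gamma_s .$$

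So $\gamma_x$ solves (4), and so does $B_\alpha=O(\pi)\gamma_x$.

Put $\beta=\min(1,|\alpha|e^{s/4})$. From (7), $B_\alpha-m_0$ and all its derivatives are $O(\beta)$, and

$$\tilde B_\alpha=e_1+2e^{s/4}\operatorname{Im}(\alpha e^{ik_0x})\,(0,-1,1)+O(|\alpha|^2e^{s/2}).\tag{S16}$$

Energy conservation shows that the spatial mean of $|\partial_xB_\alpha|^2$ is $1$.

## VII. Proof of the theorem

**Compactness.** Shift time by $\tau_*$. The Aubin–Lions–Simon lemma [15] states that local bounds on $m$ in $L^2_sH^1_x$ and on $\partial_sm$ in $L^1_sW^{-1,1}_x$ give compactness in $L^2_{\rm loc}$. By Lemma 3, the laws of $m$ are therefore tight in $L^2_{\rm loc}(\mathbb R^2)$.

The bounds on $m_x$ and $J$ also give

$$\mathbb E|m(x,s)-m(x',s')|\lesssim|x-x'|+|s-s'|^{1/2}.$$

Along a convergent subsequence, moments thus converge locally uniformly.

By Lemma 3 and Proposition 5, every limit $m$ is a weak solution of (4) with $|m|=1$. Its law is invariant under all screw translations, and

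$$\mathbb E|m_x|^2\le1,\qquad\mathbb E(|u|^2+|u_x|^2)\lesssim e^{s/2}.\tag{S17}$$

We now identify this limit.

**The Gaussian amplitude.** For a test function $f$, the derivative of $\int f^{(s-s')}\cdot u^\perp(s')$ with respect to $s'$ is quadratic in $u$ and $u_x$. Its mean absolute value is $O(\|f^{(s-s')}\|e^{s'/2})$. Hence the integral has an $L^1$ limit $V_s(f)$ as $s'\to-\infty$, and

$$\mathbb E\Big|\int f\cdot u^\perp(s)-V_s(f)\Big|\lesssim e^{s/2}.$$

Apply Lemmas 2 and 3(c) to $f^{(s-s')}$ at time $\tau_*+s'$. By Proposition 5, the error vanishes when $\varepsilon\to0$ and then $s'\to-\infty$. So $V_s(f)$ is a centered Gaussian, whose variance is the limit of (S14) at $\tau=\tau_*+s$.

Since $W/\sqrt\tau\to\infty$, Laplace's method applies to that sum. At $k_0$, the matrix $\mathsf L$ is symmetric, with unstable eigenvector $(-1,1)/\sqrt2$. The variance is therefore

$$\lim\frac{\varepsilon e^{\tau/2}}{\sqrt{8\pi\tau}}\,|\hat f_3(k_0)-\hat f_2(k_0)|^2=2e^{s/2}\,|\hat f_3(k_0)-\hat f_2(k_0)|^2 .$$

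The variable $V_s(f)$ is linear in $f$ and satisfies $V_s(f)=V_{s'}(f^{(s-s')})$. It vanishes whenever the variance above does. Consequently, there is a single standard complex Gaussian $\alpha$, determined by $m$, such that

$$V_s(f)=2e^{s/4}\int\operatorname{Im}(\alpha e^{ik_0x})\,(f_3-f_2)\,dx .$$

Put $B=B_\alpha$ and $w=m-B$. The pair $(m,B)$ is jointly invariant under screw translations. By (S16), for every $P$ with $\hat P\in C_c^\infty$,

$$\mathbb E|P*w|\le c_P\,e^{s/2}.\tag{S18}$$

It remains to show that $w=0$.

**Relative energy.** For almost every $s$, define

$$D=\mathbb E|w|^2,\qquad G=\mathbb E|w_x|^2,\qquad\Xi=\mathbb E\big[(|w|+\beta)\,|w|\,(|w|+|w_x|)\big].$$

Then $\Xi\lesssim D+G\lesssim e^{s/2}$. Invariance allows integration by parts under $\mathbb E$, and (4) gives $\dot D=\mathbb E[B_x\cdot(w\times w_x)]$.

Replace $B_x$ by $m_0'$, at a cost $O(\Xi)$. The result is $-\mathbb E[\tilde w_2\tilde w_3+2\tilde w_1\partial_x\tilde w_3]$. Since $w\cdot B=-|w|^2/2$, we have $\tilde w_1=O(|w|^2+\beta|w|)$. Hence

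$$\dot D\le\tfrac12D+c\,\Xi.\tag{S19}$$

Let $\mathcal T=B_{xx}+|B_x|^2B$. The inequality $\mathbb E|m_x|^2\le1=\mathbb E|B_x|^2$ gives

$$G\le\mathbb E[|B_x|^2|w|^2]+2\,\mathbb E[w\cdot\mathcal T].$$

Using $B_s=\frac12B\times\mathcal T$, one finds

$$\mathcal T_s+\tfrac12(\mathcal T\times B)_{xx}+\tfrac12B_{xx}\times\mathcal T=(\partial_s|B_x|^2)\,B .$$

Therefore

$$\frac d{ds}\mathbb E[w\cdot\mathcal T]=-\tfrac12\mathbb E\big[|w|^2\partial_s|B_x|^2+\mathcal T_x\cdot(w\times w_x)\big]=O(\Xi),$$

and so

$$G(s)\lesssim D(s)+\int_{-\infty}^s\Xi.\tag{S20}$$

**Improving the decay as $s\to-\infty$.** Suppose that $D+G\lesssim e^{ps}$ for some $p\ge1/2$. Apply Lemma 4 on $[s-T,s]$, with $R=e^{|s|/28}$ and $T$ a large fixed multiple of $|s|$. The defect is now zero.

Write $u=(B-m_0)+w$, and let $A_w,M_w,E_w$ be the quantities of Lemma 4 formed from $w$. On the event $|\alpha|\le R$,

$$\min\Big(1,\int_0^1|w|^2\Big)\lesssim R^{13}e^{s/2}+R^8e^{T/4}(A_w+M_w)+R^{-4/3}\int_{s-T}^se^{(s-s')/4}E_w\,ds' .$$

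The first term equals $1/R$. By (S18), the second has mean $O(TR^9e^{-T/4})$, which is below $R^{-1/3}e^{ps}$ for our choice of $T$. The third has mean $O(TR^{-1/3}e^{ps})$. Since $\mathbb P(|\alpha|>R)=e^{-R^2}$, Markov's inequality gives

$$\mathbb P\Big(\int_0^1|w|^2>R^{-1/6}\Big)\lesssim R^{-1/7}e^{ps}.$$

On $[0,1]$, the integral $\int|w|^2(|w|+|w_x|)$ is bounded both by $c\|w\|_{L^2}\|w\|_{H^1}^2$ and by $c\|w\|_{H^1}$. Use the second bound, with Cauchy–Schwarz, on the exceptional event. Use the first bound elsewhere. Since $\beta\le Re^{s/4}$ when $|\alpha|\le R$, we obtain

$$\Xi\lesssim R^{-1/14}e^{ps}=e^{(p+1/392)s}.\tag{S21}$$

Next let $P_N$ be a smooth frequency cutoff at $N$. Then

$$D\lesssim\big(\mathbb E|P_N*w|\big)^{1/2}\big(\mathbb E|w|^3\big)^{1/2}+G/N^2 .$$

By (S18) and (S21), the first term is $o(e^{s/2})$. Letting $N\to\infty$ shows that $e^{-s/2}D\to0$.

We can therefore integrate (S19) from $-\infty$. Together with (S20) and (S21), this gives $D+G\lesssim e^{(p+1/392)s}$. Iterating shows that $D+G=O(e^{ps})$ for every $p$.

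Finally, $Y=D+\int_{-\infty}^s(D+G)$ satisfies $\dot Y\le cY$, by (S19) and (S20). Choosing $p>c$ forces $Y=0$. Thus $m=B_\alpha$ for all $s$.

**Conclusion.** Every subsequence has the same limit, so Lemma 3(d) gives (3). Lemma 3(a) and the average computed below (7) give $C\to F(s)$, locally uniformly in $s$. Proposition 5 extends the convergence uniformly back to $t=0$. ∎
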